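# The symmetric traveling salesman problem in time $(2-\varepsilon)^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that solves the symmetric traveling salesman problem on $n$ cities, with arbitrary $L$-bit weights, in time $O((2-\varepsilon)^n)\,L^{O(1)}$ for an absolute constant $\varepsilon>0$. This improves the base of the 1962 algorithm of Bellman, Held and Karp. The result is unconditional and assumes nothing about the graph or the weights.

## 1. Introduction

In the symmetric traveling salesman problem (TSP) we are given integer weights $w(e)$, of at most $L$ bits each, on the edges of the complete graph on a set $V$ of $n$ vertices. We seek a *tour* (Hamiltonian cycle) of minimum weight.

### Previous results

Bellman [1] and Held and Karp [2] solved TSP in $O(n^22^n)$ steps. Improving the base 2 is a well-known open problem; see [11, §5.3]. To my knowledge, it has been improved only in special cases.

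* **Small weights.** Björklund [3] obtained time $1.657^nW\,n^{O(1)}$ for weights at most $W$. The subexponential algorithms that followed the recent refutation of the Exponential Time Hypothesis treat Hamiltonicity [10] and TSP with small weights (see the discussion in [14]).
* **Sparse graphs.** The base is below 2 for bounded degree [4] and bounded average degree [5].
* **Bipartite graphs.** Nederlof [8] obtained base $1.9999$ assuming that the matrix multiplication exponent $\omega$ equals 2. Fang, Guo, Lu and Yao [9] obtained base $1.957$ unconditionally, and also treat graphs with a sufficiently large independent set.
* **Small width.** The rank-based approach of Bodlaender, Cygan, Kratsch and Nederlof [6], with the rank bound of [7], gives deterministic time $(2+2^{\omega/2})^{\mathrm{pw}}n^{O(1)}$ on a path decomposition of width $\mathrm{pw}$.

### New results

**Theorem 1.** There are an absolute constant $\varepsilon>0$ and a randomized algorithm that finds an optimal tour of any symmetric TSP instance, with probability at least $2/3$, in time $O((2-\varepsilon)^n)\,L^{O(1)}$.

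The constant $\varepsilon$ is extremely small and is not optimized. The algorithm uses exponential space, and the proof does not cover asymmetric weights.

The first ingredient is a faster form of the rank-based approach. For a *degree vector* $D\in\{0,1,2\}^V$, let $k(D)$ be the number of entries equal to 1. Given a family $\mathcal D$ of degree vectors, call a tour *admissible* if its edges can be ordered so that every prefix has its degree vector in $\mathcal D$. Put
$$\operatorname{cost}(\mathcal D)=\sum_{D\in\mathcal D}2^{k(D)}.$$

**Theorem 2.** Given a polynomial-time membership test for $\mathcal D$, one can compute the minimum weight of an admissible tour, or report that there is none, in time $\operatorname{cost}(\mathcal D)\,(nL)^{O(1)}$ with error probability at most $2^{-n}$.

**Corollary 3.** Given a path decomposition of width $\mathrm{pw}$, TSP can be solved in randomized time $4^{\mathrm{pw}}(nL)^{O(1)}$.

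*Proof.* Give non-edges prohibitive weights. For each bag, take the vectors that are 2 on forgotten vertices, 0 on vertices not yet introduced, and arbitrary on the bag. Their cost is at most $4^{\mathrm{pw}+1}$. Every tour of the graph is admissible: order its edges by the first bag containing them. ∎

This is the base that [6] would achieve if $\omega=2$.

### Outline and credit

The container method reduces TSP to $\exp(O(n\ln d/d))$ instances, in one of which a known graph of maximum degree $d$ contains most of the optimal tour. We then show that knowing such a graph saves a factor $\exp(\Omega(n/d^{0.995}))$. For a large constant $d$, the saving exceeds the overhead.

To obtain the saving, we cut the tour into $m$ segments. A dynamic program may pass through any of their $2^m$ unions, so it can discard most of its states. With Theorem 2 this exactly breaks even at $2^n$. We then keep only states whose vertex sets are correlated with the known graph, and show that disproportionately many unions have this property.

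The use of many representations of one solution comes from [12]. Its combination with the rank bound for TSP is due to Nederlof [8]. Section 2 rederives the basis of Cygan, Kratsch and Nederlof [7]. Section 4 is a weighted version of the sparsification of Koana, Kumabe and Nederlof [10]. Section 3, which builds on classical bit scaling [13], and Sections 5 and 6 contain the new arguments.

**Conventions.** We assume that $n$ is large and, by adding a constant, that weights are nonnegative. For Theorem 1, number the edges $e_1,\dots,e_M$ and replace $w(e_i)$ by $2^Mw(e_i)+2^{i-1}$. Distinct edge sets then have distinct weights, and a tour can be read off from its weight. Let $C$ be the unique optimal tour; it is also optimal for the original weights.

## 2. Linear signatures

A *partial solution* is a multiset $F$ of edges with all degrees at most 2.

**Lemma 4** (after [7]). One can assign to each partial solution $F$, with degree vector $D$, a *signature* $\chi(F)\in\mathbb F_2^{r(D)}$, where $r(D)\le 2^{k(D)/2}$, with these properties.

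1. $\chi(\emptyset)=1$. If all degrees are 2, then $\chi(F)$ is one bit, equal to 1 exactly when $F$ is a tour.
2. If $F+e$ is a partial solution, then $\chi(F+e)=T_{D,e}\chi(F)$. The matrix $T_{D,e}$ depends only on $D$ and $e$. It and its transpose can be applied in $2^{k(D)/2}n^{O(1)}$ operations.

*Proof.* Property 1 defines the signatures for $D=\mathbf 0$ and $D=\mathbf 2$. For any other $D$ with $k(D)=0$, the graph $F$ contains a nonspanning cycle, and we put $r(D)=0$.

Otherwise, order the vertices of degree one as $z_1,\dots,z_k$ and form the groups
$$\{z_1\},\ \{z_2,z_3\},\ \dots,\ \{z_{k-2},z_{k-1}\},\ \{z_k\}.$$
A *ladder* is a perfect matching on these vertices with one edge between each two consecutive groups. There are $2^{k/2-1}$ ladders. The signature has one coordinate per ladder $Y$, equal to 1 if $F+Y$ is a single cycle.

*Changing the order.* Write $\equiv$ for an identity between sums of matchings that holds modulo 2 when each matching is replaced by the indicator that it forms a single cycle with an arbitrary fixed matching $p$. We have
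$$\{ab,ce\}+\{ac,be\}+\{ae,bc\}\equiv0,\tag{1}$$
$$\{uc,ae,bv\}\equiv\{ub,ae,cv\}+\{ua,be,cv\}+\{ub,ac,ev\}.\tag{2}$$
For (1), $p$ forms a single cycle with exactly two of the terms. For (2), two matchings on six points form a single cycle exactly when they share an even number of edges. The symmetric difference of the four terms consists of the triangles $uac$ and $bev$, and $p$ has zero or two edges in these triangles.

These identities also hold inside larger configurations. The remaining edges either contain a cycle, so that all terms vanish, or form paths that act as a matching $p$.

Swapping two vertices in one group permutes the coordinates. Now swap neighbours $b,c$ from consecutive groups $\{a,b\},\{c,e\}$, where $a$ or $e$ may be absent. A ladder containing $bc$ is unchanged. A ladder containing $be$ or $ac$ becomes a sum of two ladders by (1). A ladder containing $ae$ becomes a sum of three by (2). So any reordering is a product of $O(n^2)$ matrices with at most three nonzero entries per row.

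*Adding an edge $uv$.* The first edge has signature 1. For later edges there are three cases.

* If both ends have degree zero, append $u,v$ to the order. A ladder containing $uv$ gets value 0. Any other ladder contains edges $yu$ and $z_kv$, and inherits the value of the old ladder with $yz_k$ in their place.
* If exactly one end has degree one, rename it as the other end.
* If both ends have degree one, move them to the end of the order. A new ladder $Y$ inherits the value of the old ladder $Y+uv$. When $k=2$, we retain this single bit only if all degrees are now 2.

Finally, restore a fixed order on the vertices. ∎

## 3. Large weights: proof of Theorem 2

A *route* is a sequence $(e_1,\dots,e_n)$ of edges all of whose prefixes have degree vectors in $\mathcal D$. It is *Hamiltonian* if its edges form a tour. A graph search lists the vectors of $\mathcal D$ reachable from $\mathbf 0$; the others can be ignored.

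For $j=0,\dots,L$, put $w_j(e)=\lfloor w(e)/2^{L-j}\rfloor$. Let $\mathrm{opt}_j$ be the minimum $w_j$-weight of a Hamiltonian route. Call a Hamiltonian route *$j$-tight* if its $w_j$-weight is at most $\mathrm{opt}_j+n$. Let $\mathcal L_j(D)$ be the set of $w_j$-weights of prefixes with degree vector $D$ of $j$-tight routes.

**There are few prefix weights.** We claim that
$$|\mathcal L_j(D)|\le(n+1)\,r(D).\tag{3}$$
Take elements $\ell_1<\dots<\ell_t$ of $\mathcal L_j(D)$ in one residue class modulo $n+1$. For each $i$, choose a $j$-tight route $P_iQ_i$ whose prefix $P_i$ has degree vector $D$ and weight $\ell_i$.

Every concatenation $P_iQ_{i'}$ is a route. If $i<i'$, its weight is at most $\mathrm{opt}_j+n-(n+1)$, so it is not Hamiltonian. The matrix recording which concatenations are Hamiltonian is therefore triangular with unit diagonal. By Lemma 4 it factors through $\mathbb F_2^{r(D)}$. Hence $t\le r(D)$, proving (3).

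**Tight routes are nested.** Since $2w_{j-1}\le w_j\le2w_{j-1}+1$, we have $\mathrm{opt}_j\le2\,\mathrm{opt}_{j-1}+n$. So every $j$-tight route is $(j-1)$-tight, and
$$\mathcal L_j(D)\subseteq\mathcal L_j^+(D):=\{2\ell+i:\ \ell\in\mathcal L_{j-1}(D),\ 0\le i\le n\}.$$
Put $\mathcal L_0^+(D)=\{0\}$.

**Computing $\mathcal L_j$ from $\mathcal L_j^+$.** Form an acyclic digraph with nodes $(D,\ell)$ for $\ell\in\mathcal L_j^+(D)$. An edge $e$ gives an arc from $(D,\ell)$ to $(D+\mathbf 1_e,\ell+w_j(e))$ whenever both nodes exist. Paths from $(\mathbf 0,0)$ to $(\mathbf 2,\ell)$ are routes of weight $\ell$, and every $j$-tight route is such a path.

Label an arc that adds $e$ in position $i$ by $x_{i,e}T_{D,e}$, where the $x_{i,e}$ are indeterminates. Let $\mathrm{fw}(D,\ell)$ be the sum of the label products over all paths from $(\mathbf 0,0)$ to $(D,\ell)$. Distinct routes have distinct monomials. By Lemma 4, $\mathrm{opt}_j$ is therefore the least $\ell$ with $\mathrm{fw}(\mathbf 2,\ell)\ne0$. For $j=0$ this also decides whether an admissible tour exists.

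Let the row vector $\mathrm{bw}(D,\ell)$ be the corresponding sum over paths from $(D,\ell)$ to nodes $(\mathbf 2,\ell')$ with $\ell'\le\mathrm{opt}_j+n$. Then $\mathrm{bw}(D,\ell)\,\mathrm{fw}(D,\ell)$ is the sum of the monomials of the $j$-tight routes through $(D,\ell)$. It is nonzero exactly when $\ell\in\mathcal L_j(D)$.

Evaluate these vectors by one forward and one backward pass, at a random point over a field of characteristic 2 and size $2^{O(n+L)}$. All tested polynomials have degree $n$. By the Schwartz–Zippel lemma and a union bound, all tests in all rounds are correct with probability at least $1-2^{-n}$. Abort if a computed set violates (3).

Each $D$ has $r(D)n^{O(1)}$ nodes, and each node takes $2^{k(D)/2}n^{O(1)}$ field operations. This gives the claimed time. ∎

## 4. Reduction to bounded degree

**Lemma 5** (after [10]). For each sufficiently large constant $d$, one can list $\exp(O(n\ln d/d))$ graphs on $V$ of maximum degree at most $d$, one of which contains at least $3n/4$ edges of $C$. The time is $\exp(O(n\ln d/d))L^{O(1)}$, and the constants in the exponents are absolute.

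*Proof.* Let $\ell=\lceil256n/d\rceil$ and $\mathcal H_0=\{\emptyset\}$. To construct $\mathcal H_{j+1}$, take all edge sets $F+e$ with $F\in\mathcal H_j$, $e\notin F$, and maximum degree at most 2. Group them by degree vector. Scan each group in increasing order of weight, keeping a set if its signature is outside the span of the earlier ones.

For $j\le\ell$, every $j$-element set $F\subset C$ belongs to $\mathcal H_j$. By induction $F$ is scanned. If it were discarded, $\chi(F)$ would be a sum of signatures of lighter sets $F'$. By Lemma 4, one of the multisets $F'+(C\setminus F)$ would be a tour lighter than $C$.

There are at most $\binom{2n}{2j}$ degree vectors with sum $2j$, and each retains at most $2^j$ sets. Thus $|\mathcal H_j|\le\Delta^\ell$ for all $j\le\ell$, where $\Delta=15(n/\ell)^2$.

Let $N(F)$ count the members of $\mathcal H_\ell$ that contain $F$. When $N(F)>0$, define
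$$K(F)=F\cup\{e\notin F:\ N(F+e)\ge N(F)/\Delta\}.$$
Since $\sum_{e\notin F}N(F+e)\le\ell N(F)$, we have $|K(F)|\le\ell(\Delta+1)\le nd/16$.

Some $K(F)$ contains $C$. To see this, start with $F=\emptyset$ and add edges of $C\setminus K(F)$ to $F$, one at a time, while possible. After $\ell$ additions we would have $1\le N(F)<|\mathcal H_\ell|/\Delta^\ell\le1$, a contradiction.

List $K(F)$ for all subsets $F$ of members of $\mathcal H_\ell$. There are at most $(2\Delta)^\ell$ of them. In each, delete the edges at vertices of degree greater than $d$. There are at most $n/8$ such vertices, so at most $n/4$ edges of $C$ are lost. ∎

## 5. From a test to a cheap family

Fix a sufficiently large integer $q$ and put
$$d=q^{200},\qquad H=q\sqrt d.$$
From now on, $O(\cdot)$ hides absolute constants, $O_q(\cdot)$ hides constants depending on $q$, and $o(\cdot)$ refers to $n\to\infty$ with $q$ fixed.

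### Segments

Call $X\subseteq V$ *good* if $m:=|X|\le2n/\sqrt d$ and every $H$ consecutive vertices of $C$ include a vertex of $X$.

Put each vertex in $X$ independently with probability $1/\sqrt d$. By Harris's inequality, the second condition holds with probability at least $(1-e^{-q})^n\ge e^{-n/d}$. By Chernoff's bound, the first fails with probability at most $e^{-n/(3\sqrt d)}$. Hence
$$\Pr[X\text{ is good}]\ge\tfrac12e^{-n/d}.\tag{4}$$

A good $X$ cuts $C$ into $m$ paths, called *segments*. Their interiors $I_1,\dots,I_m$ partition $U=V\setminus X$, and each has fewer than $H$ vertices.

A *signing* $\sigma\in\{\pm1\}^m$ selects the segments with sign $+1$. Put
$$s(\sigma)=\sum_i\sigma_i\mathbf 1_{I_i}\in\{\pm1\}^U.$$
The union of the selected segments has degrees $\mathbf 1+s(\sigma)$ on $U$. Its degrees on $X$ form the *pattern* $\pi(\sigma)\in\{0,1,2\}^X$. The pattern and one sign determine all signs, so at most two signings share a pattern. Call $\sigma$ *balanced* if $|\sum_v s_v(\sigma)|\le H^2$.

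### Tests

A *test* is a pair $(\Phi,\zeta)$ with $0\le\zeta\le n/\sqrt d$ and the following properties.

* Either $\Phi(x)=h^{\mathsf T}x$ with $\|h\|_2\le\sqrt n$, or $\Phi(x)=\frac12x^{\mathsf T}Mx$ with $M$ symmetric and of operator norm at most 1.
* $\mathbb E\,e^{\Phi(x)}\le e^\zeta$ whenever $x\in\mathbb R^U$ has independent coordinates with $\mathbb E\,e^{tx_v}\le e^{t^2/2}$ for all real $t$.

For good $X$, the test is *$(\alpha,\delta)$-good* if
$$\sum_{\sigma\text{ balanced}}e^{\Phi(s(\sigma))}\ge2^me^{\zeta+\alpha n}\tag{5}$$
and, when $\Phi$ is quadratic,
$$\sum_i\max\{0,-\Phi(\mathbf 1_{I_i})\}\le\delta n.\tag{6}$$

All our tests can be evaluated to additive error 1 in polynomial time. This suffices, because the thresholds below have slack $n^{0.9}$.

**Lemma 6.** Given $X$, a test, and constants $0<\alpha\le d^{-1/2}$ and $\delta\ge0$, one can sample in time $3^mn^{O(1)}$ a family $\mathcal D$ with a polynomial-time membership test, such that the following holds. If $X$ is good and the test is $(\alpha,\delta)$-good, then with probability at least $1/n$ the tour $C$ is admissible and
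$$\operatorname{cost}(\mathcal D)\le2^n\exp\!\Big(-\alpha n+O\Big(\frac{\ln^2d}{d}+\delta^2\Big)n\Big).\tag{7}$$

*Proof.* **Construction.** Choose an integer $\theta$ uniformly between 0 and $\theta^*=\lceil\zeta+\alpha n+m\rceil\le5n/\sqrt d$. Put each pattern in a set $\mathcal R\subseteq\{0,1,2\}^X$ independently with probability
$$p=\min\{1,\ n^2\,2^{-m}e^{\theta-\zeta-\alpha n}\}.$$
Write $\bar s$ for the average coordinate of $s\in\{\pm1\}^U$. Let $\mathcal D_0$ consist of the vectors $(\pi,\mathbf 1+s)$ satisfying
$$\operatorname{dist}(\pi,\mathcal R)\le2|\bar s|m+n^{0.9},\tag{8}$$
$$\Phi(s-\bar s\mathbf 1)\ge\theta-|\bar s|(2\theta+4\delta n)-n^{0.9},\tag{9}$$
where $\operatorname{dist}$ is Hamming distance. Let $\mathcal D$ consist of all degree vectors within Hamming distance $H+2$ of $\mathcal D_0$. After tabulating the distances to $\mathcal R$ by breadth-first search, we can test membership in polynomial time.

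**A suitable signing survives.** Let $N_t$ count the balanced signings with $\Phi(s(\sigma))\ge t$. Some integer $t\in[0,\theta^*]$ satisfies
$$N_t\ge\max\{1,\ n^{-2}2^me^{\zeta+\alpha n-t}\}.$$
Indeed, if $N_{\theta^*}\ge1$, take $t=\theta^*$. Otherwise (5) gives
$$2^me^{\zeta+\alpha n}\le2^m+\sum_{t=0}^{\theta^*-1}N_te^{t+1},$$
and we take the largest summand.

If $\theta$ equals this $t$, then $pN_\theta\ge1$. With probability at least $1-e^{-1/2}>1/3$, there is then a balanced $\sigma$ with $\pi(\sigma)\in\mathcal R$ and $\Phi(s(\sigma))\ge\theta$.

**Such a signing makes $C$ admissible.** Give each segment an independent uniform time $t_i\in(0,1)$. For $\eta\in[-1,1]$, obtain $\sigma^\eta$ from $\sigma$ by resetting to $\operatorname{sign}(\eta)$ every coordinate with $t_i\le|\eta|$. As $\eta$ increases from $-1$ to $1$, the selected edges grow from $\emptyset$ to $C$, one segment at a time.

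Write $s=s(\sigma)$ and $s^\eta=s(\sigma^\eta)$. Then
$$s^\eta-\eta\mathbf 1=(1-|\eta|)s+\sum_i\xi_i\mathbf 1_{I_i},$$
where the $\xi_i$ are independent and centred, with $|\xi_i|\le2$ and variance at most $4|\eta|$. Using (6) in the quadratic case,
$$\mathbb E\,\Phi(s^\eta-\eta\mathbf 1)\ge(1-2|\eta|)\theta-4|\eta|\delta n.$$
Also $\mathbb E\sum_vs_v^\eta=\eta|U|+O_q(1)$, and the expected number of reset coordinates is $|\eta|m$.

Each of these three random variables has variance $O_q(n)$. For $\Phi$, this holds because it is a polynomial of degree at most two in the $\xi_i$, and the squares of its nonconstant coefficients sum to $O_q(n)$. By Chebyshev's inequality, we can fix the times so that all three are within $n^{3/4}$ of their means at every point of a grid of values $\eta$ with spacing $\Theta(n^{-1/4})$.

Between consecutive grid points, $O(n^{3/4})$ segments change. Since $\Phi$ is $O(\sqrt n)$-Lipschitz on $[-2,2]^U$ in the Euclidean norm, it changes there by $O_q(n^{7/8})$. Moreover, $\overline{s^\eta}=\eta+O_q(n^{-1/4})$ throughout, and each reset changes at most two pattern entries. So every $\sigma^\eta$ satisfies (8) and (9).

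Adding one segment edge by edge changes at most $H+2$ degrees. Hence $C$ is admissible.

**Cost.** Fix a value of $\bar s$ and put $\eta=|\bar s|$. Draw $s$ with independent coordinates having this mean. Each vector with exactly this average has probability at least $2^{-|U|}e^{\eta^2|U|/2}$. By Hoeffding's lemma, the centred coordinates satisfy the hypothesis in the definition of a test. Markov's inequality therefore bounds the number of these vectors satisfying (9) by
$$2^{|U|}\exp\!\big(-\eta^2|U|/2+\zeta-\theta+\eta(2\theta+4\delta n)+o(n)\big).\tag{10}$$

Next, $\sum_\pi2^{k(\pi)}=4^m$. Changing one entry has two possible outcomes, and each at most doubles $2^{k(\pi)}$. Put $r=2\eta m+n^{0.9}$. The expected sum of $2^{k(\pi)}$ over patterns satisfying (8) is at most
$$p\,4^m\sum_{i\le r}\binom mi4^i\le p\,4^m d^{r/2}\Big(1+\frac4{\sqrt d}\Big)^m\le p\,4^m\exp\!\Big(\frac{2\eta n\ln d}{\sqrt d}+\frac{8n}d+o(n)\Big).\tag{11}$$

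Multiply (10) by (11), and use $|U|+m=n$ and $\theta\le5n/\sqrt d$. The product is at most
$$2^n\exp\!\Big(n\Big[-\alpha-\frac{\eta^2}4+\eta\cdot O\Big(\frac{\ln d}{\sqrt d}+\delta\Big)+\frac8d+o(1)\Big]\Big).$$
Maximizing over $\eta$ gives a bound of the form (7). Summing over the values of $\bar s$, and passing from $\mathcal D_0$ to $\mathcal D$, add only polynomial factors.

For each $\theta$, the cost exceeds six times its expectation with probability at most $1/6$. So both conclusions hold with probability at least $1/(6(\theta^*+1))\ge1/n$. ∎

## 6. Finding a good test

**Lemma 7.** Suppose $X$ is good, and $G$ has maximum degree at most $d$ and contains at least $3n/4$ edges of $C$. From $G$ and $X$, a randomized polynomial-time algorithm produces at most four tests, each with parameters
$$(\alpha,\delta)=(q/d,\ d^{-1/2})\qquad\text{or}\qquad(\alpha,\delta)=(d^{-1/2},\ q^{10}d^{-1/2}).$$
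With probability $1-o(1)$, one of the tests is good for its parameters.

The algorithm outputs Tests 0–3 below. The case distinctions depend on $C$ and occur only in the analysis.

Let $A_0$ be the adjacency matrix of $G[U]$, and put $\rho=q^{-48}$. Call an edge $uv$ of $G[U]$ *dense* if $(A_0^3)_{uv}\ge\rho d^2$, and *sparse* otherwise. The graph $G[U]$ contains at least $3n/4-2m\ge2n/3$ edges of $C$, each inside one segment. So at least $n/3$ of these edges are dense, or at least $n/3$ are sparse.

### 6.1 Enforcing balance

For each interior size, randomly pair the segments of that size, leaving at most one unpaired. Call the pairs and the leftover segments *blocks*. For a block $a$, define
$$p_a=\mathbf 1_I-\mathbf 1_{I'}\quad\text{if it is a pair with interiors }I,I',\qquad p_a=\mathbf 1_I\quad\text{if it is a single segment}.$$
Let $P$ be the matrix with columns $p_a$; then $\|P\|^2\le2H$. Every sign vector $\tau$ on the blocks gives a balanced signing $\sigma$ with $s(\sigma)=P\tau$.

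If the pairing and $\tau$ are uniformly random, then the signs in a size class of $u$ segments are uniform among the vectors with sum $0$ or $\pm1$. There are at least $2^u/(u+1)$ such vectors. So every signing has probability at most $(n+1)^H2^{-m}$. To prove (5), it therefore suffices to show, for at least a quarter of the pairings, that
$$\ln\mathbb E_\tau\,e^{\Phi(P\tau)}\ge\zeta+2\alpha n.\tag{12}$$

Join two segments by an *auxiliary edge* if their interiors are within distance four in $G[U]$. This auxiliary graph has degree $O_q(1)$. Add an edge for each pair, and call the pair *bad* if this edge lies on a cycle of length at most four, including length two.

The expected number of bad pairs is $O_q(\sqrt n)$. Indeed, the classes with fewer than $\sqrt n$ segments contain $O_q(\sqrt n)$ segments altogether. For any other segment, expose the partners of its auxiliary neighbours. With probability $1-O_q(n^{-1/2})$ it is still unpaired, and then only $O_q(1)$ choices of its own partner make its pair bad.

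Call a pairing *typical* if it has at most $n^{3/4}$ bad pairs. A fraction $1-o(1)$ of the pairings are typical. We fix a typical pairing in the arguments below.

### 6.2 Many dense edges

Choose $g\in\{\pm1\}^U$ uniformly, and put
$$\phi=(d^{-1/2}A_0+d^{-3/2}A_0^2)\,g,\qquad\gamma^2=\frac{\rho}{100H}.$$
**Test 0** is $\Phi(x)=\gamma\phi^{\mathsf T}x$, with $\zeta=\gamma^2\|\phi\|_2^2/2$ and parameters $(q/d,d^{-1/2})$.

The covariance matrix of $\phi$ is
$$K=A_0^2/d+2A_0^3/d^2+A_0^4/d^3.$$
Its entries are nonnegative and vanish beyond distance four. Also $K_{vv}\le4$, and $K_{uv}\ge2\rho$ for dense edges. Changing one coordinate of $g$ changes $\|\phi\|_2^2$ by $O_q(1)$. By the bounded differences inequality, $\|\phi\|_2^2\le5n$ with probability $1-o(1)$. In that event Test 0 is a test; otherwise we discard it.

Suppose $C$ has at least $n/3$ dense edges, and let $t_a$ count those inside block $a$. Put $v_a=0$ for bad pairs, and for other blocks put
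$$v_a=\sum_{u\in\operatorname{supp}p_a}K_{uu}+4\rho t_a.$$
Then $v_a\le p_a^{\mathsf T}Kp_a$ and $v_a\le16H$. Moreover,
$$\operatorname{tr}K+4\rho n/3-o(n)\le\sum_av_a\le8n.$$

The function $\ln\cosh z$ increases with $|z|$ and is at least $z^2/2-z^4/12$. A linear combination $Z$ of independent signs has $\mathbb EZ^4\le3(\mathbb EZ^2)^2$. Scaling $p_a^{\mathsf T}\phi$ down to variance $v_a$ therefore gives
$$\mathbb E_g\ln\cosh(\gamma p_a^{\mathsf T}\phi)\ge\gamma^2v_a/2-\gamma^4v_a^2/4.$$
Since $\ln\mathbb E_\tau e^{\Phi(P\tau)}=\sum_a\ln\cosh(\gamma p_a^{\mathsf T}\phi)$, we obtain
$$\mathbb E_g\big[\ln\mathbb E_\tau e^{\Phi(P\tau)}-\zeta\big]\ge\tfrac23\gamma^2\rho n-32\gamma^4Hn-o(n)\ge\frac{\rho^2n}{300H}=\frac{q^3n}{300d}.$$

The bracketed quantity also has bounded differences $O_q(1)$. So for each typical pairing, (12) holds with probability $1-o(1)$ over $g$. By Markov's inequality, with probability $1-o(1)$ it holds for at least a quarter of the pairings. Then Test 0 is good.

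### 6.3 Many sparse edges

Randomly split $U$ into two sides. Let $A$ be the adjacency matrix of the sparse edges that cross the split, and let $f\le dn$ be their number. Let $f_{\rm in}$ count those with both ends in one segment.

Suppose $C$ has at least $n/3$ sparse edges. They form a forest, so they cross the split independently. With probability $1-o(1)$ we have
$$f_{\rm in}\ge n/7,\tag{13}$$
which we now assume.

Put
$$\Lambda=d/q^9,\qquad\beta=q^2/d,\qquad\kappa=q^{-12}/d.$$
Let $\Pi$ be the orthogonal projection onto the eigenspaces of $A$ whose eigenvalues exceed $\Lambda$ in absolute value, and let $B=A-A\Pi$. Then $\|B\|\le\Lambda$ and $\|B\|_F^2\le2f$. Since $\Pi$ is a polynomial in $A^2$, the matrix $B$ has the same bipartite block form as $A$.

Sparsity gives $(A^4)_{vv}=\sum_uA_{vu}(A^3)_{uv}\le\rho d^3$. Since $0\preceq\Pi\preceq A^4/\Lambda^4$,
$$|\Pi_{uv}|\le\kappa\quad\text{for all }u,v,\qquad\operatorname{rank}\Pi\le\kappa n.\tag{14}$$

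The remaining tests are these.

| Test | $\Phi(x)$ | $\zeta$ | $\alpha$ | $\delta$ |
|---|---|---|---|---|
| 1 | $\frac14x^{\mathsf T}\Pi x$ | $\kappa n$ | $q/d$ | $d^{-1/2}$ |
| 2 | $-\frac1{4\Lambda}x^{\mathsf T}Bx$ | $n/\sqrt d$ | $d^{-1/2}$ | $q^{10}d^{-1/2}$ |
| 3 | $\frac\beta2x^{\mathsf T}Bx$ | $\dfrac{\beta^2f}{2(1-\beta^2\Lambda^2)}$ | $q/d$ | $d^{-1/2}$ |

**They are tests.** Let $x$ be as in the definition, and let $z$ be a standard Gaussian vector. For $0\preceq M\prec I$,
$$\mathbb E\,e^{x^{\mathsf T}Mx/2}=\mathbb E\,e^{z^{\mathsf T}M^{1/2}x}\le\mathbb E\,e^{z^{\mathsf T}Mz/2}=\det(I-M)^{-1/2}.$$
This proves the bound for Test 1. For the others, let $B_{12}$ be the off-diagonal block of $B$, and first take the expectation over one side. For $|t|\Lambda<1$,
$$\mathbb E\,e^{t\,x^{\mathsf T}Bx/2}\le\mathbb E\,e^{t^2\|B_{12}x_2\|^2/2}\le\det(I-t^2B_{12}^{\mathsf T}B_{12})^{-1/2}\le\exp\frac{t^2f}{2(1-t^2\Lambda^2)}.$$
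Take $t=-1/(2\Lambda)$ and $t=\beta$. In both cases the exponent is at most $n/\sqrt d$.

**They satisfy (6).** Test 1 is nonnegative. For an interior $I$, (14) gives
$$0\le\mathbf 1_I^{\mathsf T}A\mathbf 1_I\le|I|^2,\qquad|\mathbf 1_I^{\mathsf T}A\Pi\mathbf 1_I|\le d\kappa|I|^2.$$
Also $\sum_i|I_i|^2\le Hn$. The left side of (6) is thus at most $Hn/(2\Lambda)$ for Test 2, and at most $\beta d\kappa Hn$ for Test 3. Both are at most the respective $\delta n$.

It remains to show that, for each typical pairing, one of Tests 1–3 satisfies (12). One of them then does so for at least a quarter of all pairings.

We use the Gibbs variational inequality in the following form. Suppose a distribution $\nu$ draws the signs $\tau_a$ successively, with conditional means $\mu_a$. Then for any function $\Psi$,
$$\ln\mathbb E_\tau e^{\Psi(\tau)}\ge\mathbb E_\nu\Psi-\frac12\sum_a\mathbb E_\nu\big[\mu_a^2(1+\mu_a^2)\big].\tag{15}$$
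This follows from the chain rule for relative entropy, since a sign with mean $\mu$ has relative entropy at most $\frac12\mu^2(1+\mu^2)$ from a uniform sign.

Define the following matrices, indexed by blocks:
$$\Gamma=P^{\mathsf T}\Pi P,\qquad\widehat A=P^{\mathsf T}AP,\qquad R=P^{\mathsf T}A\Pi P,\qquad J=P^{\mathsf T}BP=\widehat A-R.$$

#### Case 1: $\|\Gamma\|_F^2\ge q^4\kappa n$

By (14), $\Gamma_{aa}\le4H^2\kappa=4q^{-10}=:\lambda$. Also
$$\operatorname{tr}\Gamma\le\sqrt{\kappa n}\,\|\Gamma\|_F\le q^{-2}\|\Gamma\|_F^2.$$
Draw a centred Gaussian vector $z$ with covariance $\Gamma$, and put $\mu_a=\sqrt{\Gamma_{aa}/\lambda}\,\operatorname{sign}(z_a)$. The signs of two Gaussians with correlation $r$ have correlation $\frac2\pi\arcsin r$, and $r\arcsin r\ge r^2$. Hence
$$\mathbb E_z\,\mu^{\mathsf T}\Gamma\mu\ge\frac2{\pi\lambda}\|\Gamma\|_F^2.$$

For independent signs with means $\mu_a$, we have $\mathbb E\,\tau^{\mathsf T}\Gamma\tau\ge\mu^{\mathsf T}\Gamma\mu$. Apply (15) and average over $z$:
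$$\ln\mathbb E_\tau e^{\tau^{\mathsf T}\Gamma\tau/4}\ge\frac1\lambda\Big(\frac{\|\Gamma\|_F^2}{2\pi}-\operatorname{tr}\Gamma\Big)\ge\frac{\|\Gamma\|_F^2}{7\lambda}\ge\frac{q^2n}{28d}.$$
So Test 1 satisfies (12).

#### Case 2: some sign vector has $\frac12\tau^{\mathsf T}J\tau\le-10\Lambda n/\sqrt d$

For Test 2, this vector alone gives
$$\ln\mathbb E_\tau e^{\Phi(P\tau)}\ge5n/\sqrt d-m\ln2\ge3n/\sqrt d.$$
So Test 2 satisfies (12).

#### Case 3: neither of the above

We show that Test 3 satisfies (12). We bias the signs so as to recover almost all of $\zeta\approx\beta^2f/2$. The edges inside segments then give a surplus of order $\beta n$.

*Estimates on $J$.* Since $R=(\Pi P)^{\mathsf T}A(\Pi P)$, Hölder's inequality for Schatten norms gives $\|R\|_F\le d\|\Gamma\|_F$. Also $\operatorname{rank}R\le\kappa n$. As Case 1 fails,
$$\|R\|_F\le q^{-4}\sqrt{dn},\qquad|\operatorname{tr}R|\le q^{-10}n.\tag{16}$$

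Only $o(n)$ edges meet bad pairs. No edge joins the two segments of a pair that is not bad. Between two distinct blocks that are not bad pairs, all edges join the same two segments, so they contribute to $\widehat A$ with the same sign. Order the blocks arbitrarily and put $T=\frac12\operatorname{tr}J$. It follows that
$$\sum_{b<a}|\widehat A_{ab}|\ge f-f_{\rm in}-o(n),\qquad T\ge f_{\rm in}-O(n/q).\tag{17}$$

Let $Q(x)=\sum_{b<a}J_{ab}x_ax_b$, so that $\Phi(P\tau)=\beta(T+Q(\tau))$. Put
$$c=\beta q\sqrt{2Hd},\qquad\text{so that}\quad c^2=2q^7/\sqrt d.$$
A multilinear function attains its minimum over a cube at a vertex. As Case 2 fails, every $x$ with $\|x\|_\infty\le c$ satisfies
$$Q(x)\ge-c^2\big(T+10\Lambda n/\sqrt d\big)=-c^2T-20n/q^2.\tag{18}$$

*The biased distribution.* Let $Y_{ab}=\operatorname{sign}(\widehat A_{ab})$ for $b<a$. This matrix has at most $f$ nonzero entries, and at most $2Hd$ in each row. Define $\nu$ successively. Given the earlier signs, put
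$$y_a=\sum_{b<a}Y_{ab}\xi_b,$$
let $\mu_a$ be $\beta y_a$ truncated to $[-c,c]$, draw $\tau_a$ with mean $\mu_a$, and put $\xi_a=\tau_a-\mu_a$.

The $\xi_a$ are martingale differences, hence orthogonal, and $1-c^2\le\mathbb E\xi_a^2\le1$. In particular $\sum_a\mathbb E\mu_a^2\le\beta^2f$. Since $\beta f\le q^2n$, the term subtracted in (15) is at most
$$\tfrac12(1+c^2)\beta^2f\le\tfrac12\beta^2f+O(\beta n/q).\tag{19}$$

*The expectation of $Q$.* Put $z_a=\sum_{b<a}J_{ab}\xi_b$. Condition on the signs before $a$, and then substitute $\tau_b=\mu_b+\xi_b$. This gives
$$\mathbb E_\nu Q(\tau)=\sum_a\mathbb E[\mu_az_a]+\mathbb E\,Q(\mu).\tag{20}$$

By the Azuma–Hoeffding inequality, $y_a$ is subgaussian with variance parameter $2Hd$. So truncation occurs with probability at most $2e^{-q^2/2}$, and Hölder's inequality gives
$$\|\mu_a-\beta y_a\|_{L^2}=O(e^{-q^2/8}).$$
Also $\|z_a\|_{L^2}\le\|J\|\le2Hd$, which is polynomial in $q$. Replacing $\mu_a$ by $\beta y_a$ in the sum in (20) therefore changes that sum by $O(n/q)$.

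By orthogonality, $J=\widehat A-R$, and (17),
$$\sum_a\mathbb E[y_az_a]=\sum_{b<a}Y_{ab}J_{ab}\,\mathbb E\xi_b^2\ge(1-c^2)(f-f_{\rm in})-\sqrt f\,\|R\|_F-o(n).$$
Here $\beta\sqrt f\,\|R\|_F\le n/q^2$ by (16), and $\beta c^2f=O(n/q)$. Together with (18) and (20), this yields
$$\mathbb E_\nu Q(\tau)\ge\beta f-\beta f_{\rm in}-c^2T-O(n/q).\tag{21}$$

*Conclusion.* Since $\beta^2\Lambda^2=q^{-14}$, we have $\zeta\le\frac12\beta^2f+O(\beta n/q)$. Substitute (19) and (21) into (15) and subtract $\zeta$. The terms in $\beta^2f$ cancel, leaving
$$\ln\mathbb E_\tau e^{\Phi(P\tau)}-\zeta\ge\beta\big[(1-c^2)T-\beta f_{\rm in}-O(n/q)\big].$$
By (13) and (17), the right side is at least $\beta n/10\ge2qn/d$. So Test 3 satisfies (12). This completes the proof of Lemma 7. ∎

## 7. Proof of Theorem 1

Recall that $\ln d=200\ln q$. For large $q$ and either parameter pair of Lemma 7, the bound (7) is therefore at most
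$$S:=2^n\exp\!\Big(-\frac{qn}{2d}\Big).$$

For every graph $G$ listed by Lemma 5, repeat the following $\lceil n^2e^{n/d}\rceil$ times.

1. Sample $X$ as in Section 5. End this trial if $|X|>2n/\sqrt d$.
2. Construct the tests of Lemma 7.
3. For each test, sample $\mathcal D$ by Lemma 6. Run the algorithm of Theorem 2, stopping it if it exceeds the time allowed for a family of cost $S$.

Decode each returned weight into an edge set, and output the lightest of these sets that is a tour.

One listed graph contains at least $3n/4$ edges of $C$. For that graph, (4) and Lemmas 6 and 7 show that each trial finds $C$ with probability at least $e^{-n/d}/(4n)$. So the algorithm outputs $C$ with probability $1-o(1)$.

The factors $3^m$ and the time for Lemma 5 are negligible compared with $S$. The total time is
$$2^n\exp\!\Big(-\frac nd\Big(\frac q2-O(\ln q)\Big)\Big)\,n^{O_q(1)}L^{O(1)}.$$
For a sufficiently large absolute constant $q$, this is $O\big(2^ne^{-qn/(4d)}\big)L^{O(1)}$. Theorem 1 follows with $\varepsilon=2-2e^{-q/(4d)}$. ∎

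## References

1. R. Bellman. Dynamic programming treatment of the travelling salesman problem. *J. ACM* 9, 1962.
2. M. Held and R. M. Karp. A dynamic programming approach to sequencing problems. *J. SIAM* 10, 1962.
3. A. Björklund. Determinant sums for undirected Hamiltonicity. *SIAM J. Comput.* 43, 2014.
4. A. Björklund, T. Husfeldt, P. Kaski and M. Koivisto. The traveling salesman problem in bounded degree graphs. *ACM Trans. Algorithms* 8, 2012.
5. M. Cygan and M. Pilipczuk. Faster exponential-time algorithms in graphs of bounded average degree. *Inf. Comput.* 243, 2015.
6. H. L. Bodlaender, M. Cygan, S. Kratsch and J. Nederlof. Solving weighted and counting variants of connectivity problems parameterized by treewidth deterministically in single exponential time. arXiv, November 2012. Journal version in *Inf. Comput.* 243, 2015.
7. M. Cygan, S. Kratsch and J. Nederlof. Fast Hamiltonicity checking via bases of perfect matchings. *J. ACM* 65, 2018.
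8. J. Nederlof. Bipartite TSP in $O(1.9999^n)$ time, assuming quadratic time matrix multiplication. STOC 2020.
9. E. X. Fang, S. Guo, J. Lu and Y. Yao. Traveling salesman problem on graphs with proportional independent set. arXiv:2610.41178, 2026.
10. T. Koana, S. Kumabe and J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.
11. J. Nederlof. An invitation to "Fine-grained complexity of NP-complete problems". arXiv:2601.05044, 2026.
12. N. Howgrave-Graham and A. Joux. New generic algorithms for hard knapsacks. EUROCRYPT 2010.
13. H. N. Gabow. Scaling algorithms for network problems. *J. Comput. Syst. Sci.* 31, 1985.
14. M. Hajiaghayi and D. Mittal. Weighted Steiner tree in subexponential time. arXiv:2612.02338, 2026.
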